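\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{cite,amsmath,amssymb}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\bs}{\boldsymbol}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hm}{\mathrm{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\mmse}{\operatorname{mmse}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\SA}{S_{\mathrm A}}
\newcommand{\SB}{S_{\mathrm B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\bx}{\bs{x}}
\newcommand{\by}{\bs{y}}
\newcommand{\bz}{\bs{z}}
\newcommand{\bh}{\bs{h}}
\newcommand{\bq}{\bs{q}}
\newcommand{\bu}{\bs{u}}
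\newcommand{\bg}{\bs{g}}
\newcommand{\bff}{\bs{f}}
\newcommand{\bst}{\bs{s}}
\newcommand{\bA}{\bs{A}}
\newcommand{\bB}{\bs{B}}
\newcommand{\bD}{\bs{D}}
\newcommand{\bI}{\bs{I}}
\newcommand{\bJ}{\bs{J}}
\newcommand{\bK}{\bs{K}}
\newcommand{\bV}{\bs{V}}
\newcommand{\bL}{\bs{\Lambda}}
\newcommand{\bG}{\bs{\Gamma}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{State Evolution for All Iterations and Bayes-Optimality of
Expectation Propagation with Unitarily Invariant Measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Expectation propagation (EP) with unitarily invariant measurements is known to
follow state evolution (SE) for each fixed number of iterations. It is
conjectured to be Bayes-optimal when SE has a unique fixed point. This paper
proves the conjecture and extends SE to all iterations at once. The replica
formula for the mutual information is established at every noise level, for
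every limiting spectrum with finite mean and every signal distribution with
finite variance, in real and complex systems. It gives the minimum mean-square
error, and an exact criterion for the optimality of EP, whenever the replica
potential has a unique minimizer. If the posterior variance is bounded and an
explicit stability condition holds, SE is valid almost surely uniformly over
all iterations, and the iterates converge geometrically in finite dimension.
\end{abstract}

\begin{IEEEkeywords}
Compressed sensing, expectation propagation, state evolution, replica formula,
Haar matrices, Hamilton--Jacobi equations.
\end{IEEEkeywords}

\section{Introduction}
\subsection{Motivation}
\IEEEPARstart{L}{et} a real or complex $N$-dimensional signal $\bx$ with
independent and identically distributed (i.i.d.) elements be observed as
\begin{equation}\label{model}
\by=\bA\bx+\bs w .
\end{equation}
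The noise $\bs w$ has variance $\sigma^2$, and the right singular vectors of
the known matrix $\bA$ are Haar distributed. A standard algorithm for this
problem is expectation propagation (EP)~\cite{Minka,OW}, also known as
orthogonal or vector approximate message passing (AMP). Ma and Ping~\cite{MP}
predicted that its mean-square error (MSE) obeys a scalar recursion, called
state evolution (SE). Takeuchi~\cite{Tak} proved the prediction for complex
systems, and Rangan \emph{et al.}~\cite{RSF} for real ones.

These theorems leave two questions open. First, they fix the number of
iterations before $N$ tends to infinity. They do not tell us whether the
algorithm converges at a given $N$, or whether it stays close to SE when it is
left running. Second, the Bayes-optimality of EP, which is the main consequence
drawn in~\cite{Tak}, depends on a formula for the mutual information obtained
by the replica method~\cite{TUK,TCVS}. That formula has been proved only for
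special ensembles or at low signal-to-noise ratio (SNR). This paper addresses
both questions.

\subsection{Proof Strategy}
To control all iterations, we show that a fixed number $k$ of EP steps is a
contraction near a late iterate. We follow one prescribed perturbation with the
conditioning technique of~\cite{Bol,BM,Tak}. In a suitable orthogonal
decomposition the linearized dynamics is almost triangular, as in the proof of
Haagerup's inequality~\cite{Haa}, so the perturbation decays geometrically. The
exceptional probability is $O(e^{-cN})$, where $c$ is small but
\emph{independent of $k$}. We can therefore afford a union bound over a very
coarse net, which costs only a constant factor in the operator norm.

To prove the replica formula, we observe that the averaged mutual information
does not change when two eigenvectors of $\bA^\Hm\bA$ are rotated into each
other. Differentiating twice gives an exact identity between the posterior
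variances along these eigenvectors. In the limit this identity becomes a
Hamilton--Jacobi equation. Both the mutual information and the Hamiltonian are
concave, and this determines the solution. We take the Hamilton--Jacobi
viewpoint from Mourrat~\cite{Mou}, and the use of concavity to select the
solution from Chen, Mourrat, and Xia~\cite{CMX}.

\subsection{Related Work}
Fan~\cite{Fan} extended fixed-time SE to general AMP algorithms. Cademartori
and Rush~\cite{CR} obtained finite-sample bounds for vector AMP, which cover a
number of iterations of order up to $\log N/\log\log N$. Polynomial horizons
have been reached in models with Gaussian matrices~\cite{LW,CSX}, and
convergence in finite dimension was proved for $\mathbb Z_2$
synchronization at large SNR in~\cite{CFM}. Takeuchi~\cite{Tak22} proved
convergence of EP when the limit in $N$ is taken first; the covariance
identity~\eqref{consecutive} below is due to that work. Stability of fixed
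points was studied with methods of statistical physics in~\cite{CZK,TK}. We
know of no earlier SE result for~\eqref{model} with Haar singular vectors that
is uniform over all iterations.

The replica formula was proved for i.i.d.\ Gaussian matrices in~\cite{RP,BMDK},
and for products containing a Gaussian factor in~\cite{BMMK}. The closest
result to ours is that of Li, Fan, Sen, and Wu~\cite{LFSW}. They treat general
compactly supported spectra and a class of sub-Gaussian signals, under the
condition that the eigenvalues of $\sigma^{-2}\bA^\Hm\bA$ lie in a sufficiently
short interval. They state the unrestricted formula as a conjecture, and it is
listed as open in~\cite{LCHZ} even when SE has a unique fixed point. Recent
results on orthogonally invariant spin glasses~\cite{FMWW,OAI} concern models
without a planted signal and are not used here.

\subsection{Contributions}
Theorem~\ref{thm_fixed} proves fixed-time SE without the higher moments and the
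bounded posterior variance assumed in~\cite{Tak}. Theorem~\ref{thm_uniform}
makes SE uniform over all iterations under a stability condition.
Theorem~\ref{thm_replica} proves the replica formula with no restriction on the
SNR. Corollary~\ref{cor} then decides when EP is Bayes-optimal. We do not prove
that the stability condition in Theorem~\ref{thm_uniform} is necessary.

\subsection{Organization}
Section~\ref{sec_pre} collects the tools, Section~\ref{sec_model} describes the
algorithm, and Section~\ref{sec_main} states the results. The three theorems
are proved in Sections~\ref{sec_fixed}--\ref{sec_replica}. The appendices
contain the proofs of the preliminary lemmas.

\subsection{Notation}
The field $\F$ is $\mathbb R$ with $\beta=1$, or $\mathbb C$ with $\beta=2$.
Haar matrices are orthogonal or unitary accordingly. A standard Gaussian
variable $Z\in\F$ has $\E|Z|^2=1$, and complex Gaussian vectors are always
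circular. The Euclidean or Frobenius norm is $|\cdot|$. We also use the
normalized quantities $\ip{\bu}{\bu'}=N^{-1}\bu^\Hm\bu'$ and
$\|\bu\|^2=\ip{\bu}{\bu}$; a unit vector has $\|\bu\|=1$. A vector is $o(1)$ if
its norm $\|\cdot\|$ tends to zero almost surely (a.s.). The orthogonal
projection onto $\mathcal W$ is $P_{\mathcal W}$, and $W_p$ is the Wasserstein
distance. Scalar functions act on vectors element by element.

\section{Preliminaries}\label{sec_pre}
\subsection{Definitions}
In this section $\bx$ consists of the first $N$ terms of an i.i.d.\ sequence
distributed as $X$, where $\E X=0$ and $\E|X|^2=1$. The Haar matrix $\bV$ is
independent of $\bx$ and of a noise vector $\bz\in\F^N$.

A tuple of vectors \emph{converges empirically} if the empirical distribution
of its $N$ rows converges in $W_2$. Averages of continuous functions of
quadratic growth then converge, and continuous maps of linear growth preserve
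the convergence. These functions may depend continuously on convergent scalar
parameters, provided that the growth bound is locally uniform.

\begin{definition}
A \emph{block operator} $\bs E$ acts on the $n$th element of a vector by a real
symmetric $\beta\times\beta$ matrix $E_n$, with $\F$ identified with
$\mathbb R^\beta$. It is self-adjoint for $\re\ip\cdot\cdot$. We put
$\operatorname{tr}\bs E=(\beta N)^{-1}\sum_n\tr E_n$.
\end{definition}

\begin{definition}
An \emph{exploration} of $\bV$ maintains a subspace $\cS\subset\F^N$, initially
$\{\bs0\}$, on which $\bV^\Hm$ is known. A query is a vector $\bu$ determined
by $(\bx,\bz)$ and the earlier answers.
\begin{itemize}
\item For a \emph{signal query}, choose a unit vector $\bff\perp\cS$ with
$\bu\in\cS+\F\bff$, reveal $\bV^\Hm\bff$, and add $\bff$ to $\cS$.
\item For a \emph{spectral query}, choose a unit vector $\bff\perp\bV^\Hm\cS$
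with $\bu\in\bV^\Hm\cS+\F\bff$, reveal $\bV\bff$, and add $\bV\bff$ to $\cS$.
\end{itemize}
The vectors added by signal queries span $\cN$, and those added by spectral
queries span $\cG$. Thus $\cS=\cN\oplus\cG$, and the revealed vectors form
orthonormal bases of $\bV^\Hm\cN$ and $\cG$.
\end{definition}

\subsection{Results}
The first lemma says that revealed vectors behave like independent Gaussian
vectors.

\begin{lemma}\label{lem_explore}
(a) Make a fixed number of queries. The following holds a.s.\ along every
sequence of dimensions. If $\bu_1,\dots,\bu_k$ lie within $o(1)$ of $\cG$ and
their Gram matrix converges, then $(\bx,\bu_1,\dots,\bu_k)$ converges
empirically to $(X,G_1,\dots,G_k)$, where $(G_j)$ is centered Gaussian and
independent of $X$.

(b) Condition on $(\bx,\bz)$ and the first $m_0$ answers. Fix block operators
$\bs E_1,\dots,\bs E_p$ of norm at most $L$, and a subspace $\mathcal W$ of
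dimension at most $p$. Make $m$ more queries, and let $\mathcal R$ be the span
of the answers to those of one type. With probability at least $1-Ce^{-cN}$,
all unit vectors $\bg,\bg'\in\mathcal R$ satisfy
\begin{equation}
|\re\ip{\bg}{\bs E_i\bg'}-\operatorname{tr}(\bs E_i)\re\ip{\bg}{\bg'}|\le\delta
\quad(i\le p),\qquad \|P_{\mathcal W}\bg\|\le\delta .
\end{equation}
Here $c>0$ depends only on $(\delta,L)$, and $C$ only on $(\delta,L,m_0,m,p)$.
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app_explore}.
\end{IEEEproof}

Let $\eta(r;\tau)$ and $\chi(r;\tau)$ be the posterior mean and variance of $X$
given $X+\sqrt\tau Z=r$. Put $\mmse(\tau)=\E\chi(X+\sqrt\tau Z;\tau)$, so that
$0<\mmse(\tau)\le\tau/(1+\tau)$. Let $\partial$ and $\bar\partial$ be the
Wirtinger derivatives; in the real case both denote the ordinary derivative.
The real Jacobian $\nabla\eta$ is $\beta/\tau$ times the real posterior
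covariance matrix. In particular, $\partial\eta=\chi/\tau$.

\begin{lemma}\label{lem_scalar}
Locally uniformly in $\tau>0$, we have $|\eta|^2+\chi\le C(1+|r|^2)$. Suppose
that $\chi$ is bounded for all $r$ and all $\tau$ near $\tau_0$. Then, for
$\tau$ near $\tau_0$, every $r$-derivative of $\eta$ and $\chi$ of positive
order is bounded, and their first $\tau$-derivatives are $O(1+|r|)$.
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app_scalar}.
\end{IEEEproof}

For deterministic $\bK\succeq\bs0$ and standard Gaussian $\bz$, put
\begin{equation}
\cI_N(\bK)=\frac{2}{\beta N}I(\bx;\bK^{1/2}\bx+\bz),
\end{equation}
and let $\bs M(\bK)$ be the error covariance matrix of the posterior mean. We
write $i(\gamma)=\cI_1(\gamma)$, so that $i'(\gamma)=\mmse(1/\gamma)$.

\begin{lemma}\label{lem_info}
(a) The function $\cI_N$ is concave, and its derivative in a direction $\bB$ is
$N^{-1}\tr(\bB\bs M(\bK))$. The matrix $\bs M(\bK)$ is nonincreasing in $\bK$,
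and $\bs0\preceq\bs M(\bK)\preceq(\bI+\bK)^{-1}$. For $\bK\succ\bs0$, the second
derivative in the direction $\bB$ is
\begin{equation}\label{hessian}
-\frac\beta N\,\E\big[(\re\bu^\Hm\bB\bu')^2\big],
\end{equation}
where $\bu,\bu'$ are conditionally independent posterior samples, centered at
the posterior mean.

(b) Replacing $X$ by another centered variable $X'$ changes $\cI_N(\bK)$ by at
most $2\epsilon+\epsilon^2$, where $\epsilon^2=N^{-1}\tr(\bK)\,\E|X-X'|^2$.
\end{lemma}
\begin{IEEEproof}
Part (a) consists of the known gradient and Hessian formulas~\cite{PV,PP,RPD},
together with a comparison with the linear estimator. The complex case follows
by identifying $\mathbb C^N$ with $\mathbb R^{2N}$. For (b), see
Appendix~\ref{app_scalar}.
\end{IEEEproof}

\section{System Model}\label{sec_model}
\subsection{Assumptions}
\begin{assumption}\label{as_x}
The signal consists of the first $N$ terms of an i.i.d.\ sequence distributed
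as $X$, with $\E X=0$ and $\E|X|^2=1$.
\end{assumption}

\begin{assumption}\label{as_A}
In the singular-value decomposition $\bA=\bs U\bs\Sigma\bV^\Hm$, the matrix
$\bV$ is Haar and independent of $(\bs U,\bs\Sigma,\bx,\bs w)$. Write
\[
\bK=\sigma^{-2}\bA^\Hm\bA=\bV\bG\bV^\Hm,\qquad
\bG=\operatorname{diag}(\lambda_1,\dots,\lambda_N).
\]
The empirical distribution of the $\lambda_n$ converges weakly to a
distribution $\mu$ that has finite mean $\bar\lambda$ and is not a point mass.
\end{assumption}

We condition on $\bG$ and treat it as deterministic. A compression rate
$\delta<1$ gives $\mu$ an atom at zero. A point mass would describe a scalar
channel without interference.

Let $\bz$ be $\sigma^{-1}\bs U^\Hm\bs w$, truncated or padded to length $N$ with
independent standard Gaussian elements. Then
$\sigma^{-2}\bA^\Hm\bs w=\bV\bG^{1/2}\bz$.

\begin{assumption}\label{as_w}
The noise is independent of $(\bx,\bA)$, and
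$N^{-1}\sum_n\psi(\lambda_n)|z_n|^2\to\int\psi\,d\mu$ a.s.\ for every bounded
continuous $\psi$.
\end{assumption}

This covers white Gaussian noise and the noise model of~\cite{Tak}.
Assumptions~\ref{as_x}--\ref{as_w} are in force from now on.

\subsection{Expectation Propagation}
Define
\begin{equation}
\varphi(v)=\int\frac{\lambda\,d\mu(\lambda)}{1+v\lambda},\qquad
\SA(v)=\frac1{\varphi(v)}-v,\qquad
\SB(\tau)=\Big(\frac1{\mmse(\tau)}-\frac1\tau\Big)^{-1}.
\end{equation}
The SE equations are
\begin{equation}\label{SE}
\bar v_0=1,\qquad \bar\tau_t=\SA(\bar v_t),\qquad \bar v_{t+1}=\SB(\bar\tau_t).
\end{equation}
The algorithm starts from $\tilde\bx_0=\bs0$ and $v_0=1$. Module A computes
\begin{equation}\label{modA}
\bs r_t=\tilde\bx_t+\frac{(\bI+v_t\bK)^{-1}\bA^\Hm(\by-\bA\tilde\bx_t)}
{\sigma^2\varphi(v_t)},\qquad \tau_t=\SA(v_t).
\end{equation}
Module B computes the estimate $\hat\bx_t=\eta(\bs r_t;\tau_t)$ and
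\begin{equation}\label{modB}
\alpha_t=\frac1{N\tau_t}\sum_{n}\chi(r_{t,n};\tau_t),\qquad
\tilde\bx_{t+1}=\frac{\hat\bx_t-\alpha_t\bs r_t}{1-\alpha_t},\qquad
v_{t+1}=\theta\,\frac{\tau_t\alpha_t}{1-\alpha_t}+(1-\theta)\bar v_{t+1}.
\end{equation}
Here $\theta\in[0,1]$ is a fixed parameter. \emph{The choice $\theta=1$ is
exactly the algorithm analyzed in~\cite{Tak}.} The choice $\theta=0$ takes the
variances from SE, while $\alpha_t$ remains empirical. The recursion is well
defined as long as $\alpha_t<1$.

\subsection{Error Recursion}
The errors $\bq_t=\tilde\bx_t-\bx$ and $\bh_t=\bs r_t-\bx$ satisfy
$\bq_0=-\bx$ and
\begin{equation}\label{error}
\bs m_t=\Lambda_{v_t}(\bG)\bV^\Hm\bq_t+\nu_{v_t}(\bG)\bz,\qquad
\bh_t=\bV\bs m_t,\qquad \bq_{t+1}=Q(\bx,\bh_t;\tau_t,\alpha_t),
\end{equation}
where
\[
\Lambda_v(\lambda)=1-\frac{\lambda}{\varphi(v)(1+v\lambda)},\quad
\nu_v(\lambda)=\frac{\sqrt\lambda}{\varphi(v)(1+v\lambda)},\quad
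Q(x,h;\tau,\alpha)=\frac{\eta(x+h;\tau)-x-\alpha h}{1-\alpha}.
\]
The functions $\Lambda_v$ and $\nu_v$ are bounded and smooth in $v>0$,
uniformly in $\lambda$. Expanding the integrands gives, for all $v,v'>0$,
\begin{equation}\label{idA}
\int\Lambda_v\,d\mu=0,\qquad \int\Lambda_v^2\,d\mu=\SA'(v),\qquad
\int(v\Lambda_v\Lambda_{v'}+\nu_v\nu_{v'})\,d\mu=\SA(v).
\end{equation}

For module B, fix $\tau$ and put $H=\sqrt\tau Z$, $R=X+H$,
$\alpha=\mmse(\tau)/\tau$, and $v=\SB(\tau)$. Then $Q=Q(X,H;\tau,\alpha)$
equals $v\{(\eta(R;\tau)-X)/\mmse(\tau)-H/\tau\}$. Stein's lemma and the
orthogonality principle give
\begin{equation}\label{idB}
\E[H^*Q]=0,\qquad \E[Q^*X]=-v,\qquad \E[Q^*\psi]=-\frac v\tau\E[H^*\psi],
\end{equation}
for every square-integrable function $\psi$ of $R$ and of noise independent of
$(X,H)$. Taking $\psi=Q+X$ shows that $\E|Q|^2=v$.

By~\eqref{hessian} with $N=1$, we have
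$\mmse'(\tau)=\beta^{-1}\E\tr(\nabla\eta)^2$. Hence
\begin{equation}\label{derB}
\SB'(\tau)=\frac{\mmse'(\tau)-\alpha^2}{(1-\alpha)^2}
=\beta^{-1}\E\tr(\nabla_hQ)^2 .
\end{equation}
Thus $\SA$ is increasing from $\SA(0)=1/\bar\lambda$, and $\SB$ is
nondecreasing with values in $(0,1]$. It follows that $\bar v_t$ decreases to
the largest fixed point $v_\infty\in(0,1]$ of $\SB\circ\SA$. We put
$\tau_\infty=\SA(v_\infty)$.

\section{Main Result}\label{sec_main}
Let the deviation from SE in iteration $t$ be
\[
\Delta_t=|v_t-\bar v_t|+\big|\|\bq_t\|^2-\bar v_t\big|
+\big|\|\bh_t\|^2-\bar\tau_t\big|
+\big|\|\hat\bx_t-\bx\|^2-\mmse(\bar\tau_t)\big| .
\]

\begin{theorem}\label{thm_fixed}
For each fixed $t$, a.s.\ the first $t$ iterations are well defined for all
large $N$, and $\Delta_t\to0$ as $N\to\infty$. Moreover, $(\bx,\bh_t)$
converges empirically to $(X,\sqrt{\bar\tau_t}Z)$.
\end{theorem}

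The long-time behavior involves two numbers. Put
$\alpha(\tau)=\tau^{-1}\E\chi(X+\sqrt{\tau_\infty}Z;\tau)$ and
\begin{equation}
\kappa=\SA'(v_\infty)\SB'(\tau_\infty),\qquad
\kappa_\perp=\SA'(v_\infty)\,\frac{d}{d\tau}
\frac{\tau\alpha(\tau)}{1-\alpha(\tau)}\bigg|_{\tau=\tau_\infty}.
\end{equation}
The first is the slope of SE at its limit. The second measures how an error in
the postulated variance propagates when the true variance is unchanged.

\begin{theorem}\label{thm_uniform}
Suppose that $\chi(r;\tau)$ is bounded for all $r$ and all $\tau$ near
$\tau_\infty$, and that
\begin{equation}\label{stable}
\kappa<1,\qquad \theta|\kappa_\perp|<1 .
\end{equation}
Then a.s.\ all iterations are well defined for all large $N$, and
\begin{equation}\label{uniform}
\lim_{N\to\infty}\ \sup_{t\ge0}\Delta_t=0 .
\end{equation}
There are constants $C$ and $\varrho<1$ such that, a.s.\ for all large $N$, the
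limit $\hat\bx_\infty=\lim_t\hat\bx_t$ exists and
$\|\hat\bx_t-\hat\bx_\infty\|\le C\varrho^t$ for every $t$. For a fixed
ensemble of matrices $\bA$, the condition $\kappa<1$ holds for Lebesgue-almost
every $\sigma^2$.
\end{theorem}

\begin{remark}
The bound on $\chi$ is a locally uniform version
of~\cite[Assumption~4]{Tak}. It holds for bounded and for Bernoulli--Gaussian
signals. For such signals and $\theta=0$, Theorem~\ref{thm_uniform} applies at
almost every noise level with no further hypothesis. We make no claim about the
cases in which~\eqref{stable} fails.
\end{remark}

To state the Bayes limit, define for $v\ge0$
\begin{equation}\label{gamma}
\gamma(v)=\frac1{\SA(v)}
=\frac{\int\lambda(1+v\lambda)^{-1}d\mu}{\int(1+v\lambda)^{-1}d\mu},\qquad
e(v)=\int\frac{v\,d\mu}{1+v\lambda}=\frac v{1+v\gamma(v)},
\end{equation}
and the potential
\begin{equation}\label{potential}
\Psi_\mu(v)=i(\gamma(v))+\int\log(1+v\lambda)\,d\mu(\lambda)-\log(1+v\gamma(v)).
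\end{equation}
Differentiation gives
\begin{equation}\label{Psider}
\Psi_\mu'(v)=\gamma'(v)\{\mmse(\SA(v))-e(v)\},\qquad \gamma'(v)<0 .
\end{equation}
The stationary points are therefore exactly the fixed points of SE. The
derivative is negative near $0$ and nonnegative on $[1,\infty)$. Thus every
minimizer of $\Psi_\mu$ on $[0,1]$ is a fixed point, and it also minimizes
$\Psi_\mu$ on $[0,\infty)$.

\begin{theorem}\label{thm_replica}
Let the noise be white Gaussian, and suppose that
$N^{-1}\tr\bK\to\bar\lambda$.

(a) Almost surely and in $L^1$,
\begin{equation}\label{replica}
\cI_N(\bK)\to\cJ(\mu):=\min_{0\le v\le1}\Psi_\mu(v).
\end{equation}

(b) If the minimizer $v_*$ is unique, then the minimum mean-square error (MMSE)
given $\bA$ satisfies
\begin{equation}\label{MMSE}
\E\big[\|\bx-\E[\bx|\by,\bA]\|^2\,\big|\,\bA\big]\to e(v_*)
\quad\text{in }L^1 .
\end{equation}
For a fixed ensemble of matrices $\bA$, the minimizer is unique for all but
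countably many $\sigma^2$.
\end{theorem}

Equation~\eqref{PsiPhi} below expresses $\Psi_\mu$ through the R-transform and
identifies~\eqref{replica} with the formula conjectured
in~\cite{TUK,TCVS,BMMK,LFSW}. Some control of outlying eigenvalues, such as the
condition on $\tr\bK$, is needed: one exponentially large eigenvalue can reveal
a binary signal completely.

\begin{corollary}\label{cor}
In the setting of Theorem~\ref{thm_replica}(b), the limiting MSE of EP, as
$N\to\infty$ and then $t\to\infty$, exceeds the MMSE by
$e(v_\infty)-e(v_*)\ge0$. Hence EP is Bayes-optimal if and only if
$v_\infty=v_*$. This is always so when SE has a unique fixed point. If
$v_\infty=v_*$ and the hypotheses of Theorem~\ref{thm_uniform} hold, then
$\|\hat\bx_\infty-\E[\bx|\by,\bA]\|\to0$ in probability.
\end{corollary}
\begin{IEEEproof}
The limiting MSE is $\mmse(\tau_\infty)=e(v_\infty)$. The function $e$ is
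strictly increasing, and $v_*\le v_\infty$ because $v_\infty$ is the largest
fixed point. For the last claim, project $\hat\bx_\infty$ onto the ball of
radius $3$, and set it to zero if it is undefined. This does not change it for
large $N$, and it makes the squared error uniformly integrable. The expected
squared error then tends to $e(v_\infty)$. By the orthogonality principle, the
expected squared distance to the posterior mean tends to
$e(v_\infty)-e(v_*)=0$.
\end{IEEEproof}

\section{Proof of Theorem~\ref{thm_fixed}}\label{sec_fixed}
Explore $\bV$ with the queries $\bq_0,\bs m_0,\dots,\bq_T,\bs m_T$, for a fixed
$T$. We show by induction that, a.s.,
\begin{equation}\label{induction}
v_t\to\bar v_t,\qquad P_\cG\bq_t=o(1),\qquad
\ip{\bq_s}{\bq_t}\to\bar v_t\quad(s=t-1,t),
\end{equation}
where $s=-1$ is omitted. For $t=0$ this follows from
Lemma~\ref{lem_explore}(a).

\subsection{Module A}
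Since $\bq_t\in\cS$, the vector $\bV^\Hm\bq_t$ lies within $o(1)$ of
$\bV^\Hm\cN$, and the same is true for $\bq_{t-1}$. Replacing $v_s$ by
$\bar v_s$ in~\eqref{error} changes $\bs m_s$ by $o(1)$. Apply
Lemma~\ref{lem_explore}(b) with $m_0=0$, together with the Borel--Cantelli
lemma. The operators are the matrices $\Lambda_{\bar v_s}(\bG)$ and their
pairwise products. The space $\mathcal W$ contains the vectors
$\nu_{\bar v_s}(\bG)\bz$ and their images under these operators.
By~\eqref{idA} and Assumption~\ref{as_w},
\[
P_{\bV^\Hm\cN}\bs m_t=o(1),\qquad
\ip{\bs m_s}{\bs m_t}\to\int(\bar v_t\Lambda_{\bar v_s}\Lambda_{\bar v_t}
+\nu_{\bar v_s}\nu_{\bar v_t})\,d\mu=\bar\tau_t\quad(s=t-1,t).
\]
As $\bh_t\in\cS$, it follows that $\bh_t$ lies within $o(1)$ of $\cG$.

\subsection{Module B}
By Lemma~\ref{lem_explore}(a), $(\bx,\bh_{t-1},\bh_t)$ converges empirically to
$(X,H_{t-1},H_t)$. Here $H_t$ has variance $\bar\tau_t$, and $H_{t-1}-H_t$ is
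independent of $(X,H_t)$. The growth bound in Lemma~\ref{lem_scalar} gives
\[
\alpha_t\to\mmse(\bar\tau_t)/\bar\tau_t<1,\qquad v_{t+1}\to\bar v_{t+1},\qquad
\|\hat\bx_t-\bx\|^2\to\mmse(\bar\tau_t).
\]
It also shows that $\bq_{t+1}$ converges empirically, jointly with these
vectors, to the variable $Q$ of~\eqref{idB} with $\tau=\bar\tau_t$. In
particular, $\|\bq_{t+1}\|^2\to\bar v_{t+1}$.

Along subsequences, any unit vectors of $\cG$ converge jointly to a multiple of
$H_t$ plus an independent Gaussian variable. Since $\E[H_t^*Q]=0$, we obtain
$P_\cG\bq_{t+1}=o(1)$.

Finally, $\bq_t+\bx$ converges to a function $\psi$ of $X+H_{t-1}$ with
$\E[H_{t-1}^*\psi]=0$; for $t=0$ we have $\psi=0$. Gaussian regression of $H_t$
on $H_{t-1}$ gives $\E[H_t^*\psi]=0$. Then~\eqref{idB} yields
$\E[Q^*(\psi-X)]=\bar v_{t+1}$. This completes the induction and proves
Theorem~\ref{thm_fixed}. We have also shown that
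\begin{equation}\label{consecutive}
\|\bq_{t+1}-\bq_t\|^2\to\bar v_t-\bar v_{t+1},\qquad
\|\bh_{t+1}-\bh_t\|^2\to\bar\tau_t-\bar\tau_{t+1}.
\end{equation}

\section{Proof of Theorem~\ref{thm_uniform}}\label{sec_uniform}
In this section $v,\tau,\alpha$ stand for
$v_\infty,\tau_\infty,\alpha(\tau_\infty)$. We put $l^2=\SA'(v)$ and
$d^2=\SB'(\tau)$, so that $\kappa=l^2d^2$. A constant $C$ without arguments
depends only on $\mu$, $\theta$, and the distribution of $X$.

We take a large $T$ and write $\bh=\bh_T$ and $\bq=\bq_T$. The \emph{history}
consists of $(\bx,\bz)$ and the exploration in Section~\ref{sec_fixed}. A
statement holds \emph{eventually} if, for each sufficiently large $T$, it holds
a.s.\ for all large $N$. By Section~\ref{sec_fixed}, $(\bx,\bh,\bq)$ converges
empirically. By~\eqref{consecutive}, its limit tends in $W_2$, as $T\to\infty$,
to the distribution of $(X,H,Q)$ in~\eqref{idB}.

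\subsection{Linearization}
The state $\bst_t=(\bh_t,\tau_t)$ belongs to $\F^N\times\mathbb R$, with
squared norm $\|\bh_t\|^2+\tau_t^2$. Write $\bst_{t+1}=F_t(\bst_t)$, and let $F$
be the same map with $\bar v_{t+1}$ replaced by $v$. We linearize $F$ at
$\bst_\circ=(\bh,\tau)$.

Let $\bD=\nabla_hQ(\bx,\bh;\tau,\alpha)$. This is a block operator. By
Lemma~\ref{lem_scalar}, there is a bound $L$ on $\nabla_hQ$ that is valid for
all parameters near $(\tau,\alpha)$. Put $\bL=\bV\Lambda_v(\bG)\bV^\Hm$ and
\begin{gather*}
\bs a=\frac{\nabla\chi(\bx+\bh;\tau)}\tau,\qquad
\bs p=\frac{\bq-\bh}{1-\alpha},\qquad
\bs p_1=\frac{d}{d\tau'}Q(\bx,\bh;\tau',\alpha(\tau'))\Big|_{\tau'=\tau},\\
\bs n=\bV\{\partial_v\Lambda_v(\bG)\bV^\Hm\bq+\partial_v\nu_v(\bG)\bz\}.
\end{gather*}
These vectors eventually have norm at most $C$. For a block operator $\bD'$,
define the real-linear map
$\bJ(\bD'):(\dot\bh,\dot\tau)\mapsto(\dot\bh',\dot\tau')$ by
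\begin{equation}\label{Jac}
\begin{aligned}
\dot\bq&=\bD'\dot\bh+\bs p\re\ip{\bs a}{\dot\bh}+\bs p_1\dot\tau,&
\dot v&=\theta\Big\{\frac{\tau\re\ip{\bs a}{\dot\bh}}{(1-\alpha)^2}
+\frac{\kappa_\perp}{l^2}\dot\tau\Big\},\\
\dot\bh'&=\bL\dot\bq+\bs n\dot v,& \dot\tau'&=l^2\dot v .
\end{aligned}
\end{equation}
Let $\mathfrak D(\epsilon)$ be the convex set of block operators with
$\|\bD'\|_\op\le L$ and $\operatorname{tr}(\bD'-\bD)^2\le\epsilon^2$.

\begin{lemma}\label{lem_lin}
Given $\omega,\epsilon\in(0,1)$, there are $\epsilon_0>0$ and a deterministic
sequence $\zeta_T\to0$ such that the following hold eventually. Let
$\mathcal B$ be the ball of radius $\epsilon_0$ around $\bst_\circ$.

(a) For $\bst,\bst'\in\mathcal B$, we have $F(\bst)-F(\bst')=\bJ(\bst-\bst')$,
where $\|\bJ-\bJ(\bD')\|_\op\le\omega$ for some
$\bD'\in\mathfrak D(\epsilon)$.

(b) For $t\ge T$, we have $\|F_t-F\|\le C|\bar v_{t+1}-v|\le\zeta_T$ on
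$\mathcal B$. Also, $\|\bst_T-\bst_\circ\|\le\zeta_T$ and
$\|F(\bst_\circ)-\bst_\circ\|\le\zeta_T$.
\end{lemma}
\begin{IEEEproof}
The empirical coefficient in~\eqref{modB} is a Lipschitz function of the state,
so $F$ is well defined on $\mathcal B$ for small $\epsilon_0$. We have
$\partial_\alpha Q=(Q-h)/(1-\alpha)$. By the chain rule, the derivative of $F$
at $\bst\in\mathcal B$ has the form~\eqref{Jac}, with all coefficients
evaluated at $\bst$ and expectations replaced by empirical averages.

By Lemma~\ref{lem_scalar}, the coefficients in module B are continuous
functions of linear growth of the elements of $\bx$ and the state. The squared
elements of $(\bx,\bh)$ are uniformly integrable under the limiting empirical
distributions, uniformly in $T$. Hence, for small $\epsilon_0$ and large $T$,
the scalars, the vectors, and $\bL$ are arbitrarily close in norm to those
in~\eqref{Jac}, and the block operator belongs to $\mathfrak D(\epsilon)$.
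Averaging along the segment from $\bst'$ to $\bst$ proves (a). Part (b) follows
from the smoothness in $v$, Theorem~\ref{thm_fixed}, and~\eqref{consecutive}.
\end{IEEEproof}

\subsection{Technical Lemma}
Put $\cD\bu=\bD\bu+\bs p\re\ip{\bs a}{\bu}$. In the next lemma, inner products
denote their limits as $N\to\infty$ and then $T\to\infty$.

\begin{lemma}\label{lem_stein}
We have $\operatorname{tr}\bD\to0$ and $\operatorname{tr}\bD^2\to d^2$ in this
limit. For every $c\in\F$,
\begin{gather}
\ip{\bh}{\cD(c\bh)}=\ip{\bh}{\bs p_1}=\ip{\bq}{\bs p_1}=0,\label{st1}\\
|\ip{\bh}{\cD(c\bq)}|\le\tau d^2|c|,\qquad
|\ip{\bq}{\cD(c\bh)}|\le\tau d^2|c| .\label{st2}
\end{gather}
\end{lemma}
\begin{IEEEproof}
Write $(\nabla_hQ)u=Q_1u+Q_2u^*$, where $Q_1=\partial Q$, and
$Q_2=\bar\partial Q$ in the complex case and $Q_2=0$ in the real case. The
function $Q_1=(\chi/\tau-\alpha)/(1-\alpha)$ is real and has mean zero.
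By~\eqref{derB}, $\E Q_1^2+\E|Q_2|^2=d^2$. This gives the two traces.

Let $dQ_1[u]$ be the derivative of $Q_1$ in the direction $u$. For a function
$u$ of $(X,H)$, the limit of $\cD\bu$ is $Q_1u+Q_2u^*+(Q-H)\E\,dQ_1[u]$.
Stein's lemma states that $\E[H^*\psi]=\tau\E\partial\psi$ and
$\E[H\psi]=\tau\E\bar\partial\psi$. In the complex case
$\partial Q_2=\bar\partial Q_1$. In both cases we therefore get
\[
\ip{\bh}{\cD\bu}=\tau\E\,\partial(Q_1u+Q_2u^*)-\tau\E\,dQ_1[u]
=\tau\E[Q_1\partial u+Q_2\partial u^*].
\]
This vanishes for $u=cH$. For $u=cQ$ it equals
$b(c):=\tau(c\,\E Q_1^2+c^*\E|Q_2|^2)$, and $|b(c)|\le\tau d^2|c|$.

Another application of Stein's lemma gives
\[
\ip{\bq}{\cD(c\bh)}=b(c)+\beta\tau(\re c)\,\E[Q^*\bar\partial Q_1]
+\beta\tau v(\re c)\,\E\,\partial\bar\partial Q_1 .
\]
The last two terms cancel, by~\eqref{idB} with $\psi=\bar\partial Q_1$. This
proves~\eqref{st2}.

Finally, $\E[H^*Q(X,H;\tau',\alpha(\tau'))]=0$ for every $\tau'$ near $\tau$,
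by Stein's lemma and the definition of $\alpha(\tau')$. Differentiation gives
$\ip{\bh}{\bs p_1}=0$. The limit of $\bs p_1$ is a function of $X+H$,
so~\eqref{idB} gives $\ip{\bq}{\bs p_1}=0$.
\end{IEEEproof}

\subsection{Decay of One Perturbation}
\begin{lemma}\label{lem_one}
There are constants $C_1,c_0,\epsilon_1>0$ and $\varrho_1<1$ such that,
eventually, the history has the following property. For every $k$, every unit
vector $\bu\in\F^N\times\mathbb R$, and all
$\bD_1,\dots,\bD_k\in\mathfrak D(\epsilon_1)$ determined by the history,
\begin{equation}\label{one}
\Pr\big(\|\bJ(\bD_k)\cdots\bJ(\bD_1)\bu\|>C_1\varrho_1^k\ \big|\
\text{history}\big)\le C(k,T)\,e^{-c_0N}.
\end{equation}
\end{lemma}
\begin{IEEEproof}
Continue the exploration. First query the $\F^N$-component of $\bu$. In each of
the $k$ steps~\eqref{Jac}, make the signal query $\dot\bq$ and then the
spectral query $\bV^\Hm\dot\bh'$. These are legitimate queries because
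$\bV^\Hm\bs n$ is determined by the history. All the vectors $\dot\bq$ and
$\dot\bh$ lie in the final space $\cS=\cN\oplus\cG$.

Replace $\bq$ and $\bh$ by their projections onto $\cN$ and $\cG$. These
projections are determined by the history, and they differ from $\bq$ and $\bh$
by $o(1)$. Let $\cN_1$ and $\cG_1$ be the orthogonal complements of $\bq$ in
$\cN$ and of $\bh$ in $\cG$.

\emph{Step 1: Approximate identities.}
Fix a small $\delta>0$. We write $\approx$ for equality up to an error of norm
$C\delta$, when the arguments have norm at most one. We claim that, outside an
event of conditional probability $C(k,T)e^{-c_0N}$, with $c_0$ and $\epsilon_1$
depending on $\delta$ but not on $k$ or $T$,
\begin{gather}
P_\cG\cD P_\cG\approx0,\qquad P_\cG\bs p_1\approx\bs0,\qquad
(\bD_j-\bD)P_\cG\approx0,\label{E1}\\
\|\bD\bg\|\approx d\|\bg\|,\qquad
\ip{\bs a}{\bg}\approx\ip{\bs p}{\bg}\approx\ip{\bD(c\bq)}{\bg}\approx0
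\qquad(\bg\in\cG_1,\ c\in\F),\label{E2}\\
P_\cN\bL P_\cN\approx0,\qquad P_\cN\bs n\approx\bs0,\qquad
\ip{\bh}{\bs n}\approx0,\label{E3}\\
\|\bL\bff\|\approx l\|\bff\|,\qquad
\ip{\bh}{\bL\bff}\approx l^2\ip{\bq}{\bff}\qquad(\bff\in\cN).\label{E4}
\end{gather}

Consider first the parts of $\cG$ and $\cN$ that belong to the history. By
Lemma~\ref{lem_explore}(a), the unit vectors in this part of $\cG_1$ converge,
along subsequences, to standard Gaussian variables independent of the limit of
$(\bx,\bh)$. Together with Lemma~\ref{lem_stein}, this gives~\eqref{E2} and the
first two relations of~\eqref{E1} eventually. For a unit vector $\bg$ in this
part of $\cG$ and any threshold $K$,
\[
\|(\bD_j-\bD)\bg\|^2\le\beta K^2\epsilon_1^2
+4L^2\|\bg\,1_{\{|\bg|>K\}}\|^2 .
\]
The limit of the last norm is a standard Gaussian tail, which does not depend
on $T$. Choose $K$ large and then $\epsilon_1\le\delta$ small to obtain the
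third relation of~\eqref{E1}.

Relations~\eqref{E3} and~\eqref{E4} for the history follow from the computation
for module A in Section~\ref{sec_fixed}. In particular, $\ip{\bh}{\bs n}$ tends
to $\int(v\Lambda_v\partial_v\Lambda_v+\nu_v\partial_v\nu_v)d\mu$. This is zero,
as we see by differentiating the last identity of~\eqref{idA} in $v'$.

For the newly revealed vectors, use Lemma~\ref{lem_explore}(b) with tolerance
$\delta^2$. For $\cG$, take the operators $\bD$, $\bD^2$, and $(\bD_j-\bD)^2$.
For $\bV^\Hm\cN$, take $\Lambda_v(\bG)$ and its square. Let $\mathcal W$ contain
the subspace explored in the history and the vectors $\bs a,\bs p,\bs p_1$, or
their spectral counterparts and $\bV^\Hm\bs n$, respectively. Let it also
contain the images of their span under these operators. This controls the new
vectors and all the cross terms. The exponent depends only on $\delta$ and the
norms of the operators, which proves the claim.

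\emph{Step 2: Triangular structure.}
Decompose
\[
\dot\bh=\bff+c_1\bq+c_2\bh+\bg,\qquad \bff\in\cN_1,\quad \bg\in\cG_1,
\]
and mark the components of $\dot\bh'$ with primes. Each inequality in this step
holds up to an additive error $C\delta\|(\dot\bh,\dot\tau)\|$.

By self-adjointness, \eqref{E1}, \eqref{E2}, and~\eqref{E4} give
$P_\cG(\bD_j-\bD)\approx0$, $\|P_{\cG_1}\bD\|_\op\le d+C\delta$,
$\|P_\cN\bL\|_\op\le l+C\delta$, and $P_\cN\bL\bh\approx l^2\bq$. Using
\eqref{E1}--\eqref{E3} and $\dot\bq\in\cN\oplus\cG$, we find
\begin{equation}\label{back}
P_\cG\dot\bq\approx P_{\cG_1}\bD\bff+\tau^{-1}\ip{\bh}{\cD(\bff+c_1\bq)}\bh,
\qquad P_\cN\dot\bh'\approx P_\cN\bL P_\cG\dot\bq .
\end{equation}
The operator $P_\cN\bL$ sends the multiple of $\bh$ to a multiple of $\bq$.
Hence~\eqref{st2} gives
\[
\|\bff'\|\le\sqrt\kappa\,\|\bff\|,\qquad |c_1'|\le\kappa|c_1|+C\|\bff\| .
\]
Next, \eqref{E3} and~\eqref{E4} give
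$\tau c_2'\approx l^2\ip{\bq}{\dot\bq}+\ip{\bh}{\bL P_\cG\dot\bq}$.
By~\eqref{st1} and~\eqref{E2}, neither $\dot\tau$ nor $\bg$ contributes to
$\ip{\bq}{\dot\bq}$. Thus~\eqref{st2} and~\eqref{back} yield
\[
|c_2'|\le\kappa|c_2|+C(\|\bff\|+|c_1|).
\]
Since $\ip{\bs a}{\bg}\approx0$, the definition~\eqref{Jac} gives
\[
|\dot\tau'|\le\theta|\kappa_\perp||\dot\tau|+C(\|\bff\|+|c_1|+|c_2|).
\]
Finally,
$\|\bg'\|\le\|\dot\bh'\|\le l\|\dot\bq\|+C\|P_\cG\dot\bq\|+C|\dot v|$,
so~\eqref{E2} gives
\[
\|\bg'\|\le\sqrt\kappa\,\|\bg\|+C(\|\bff\|+|c_1|+|c_2|+|\dot\tau|).
\]

The vector $(\|\bff\|,|c_1|,|c_2|,|\dot\tau|,\|\bg\|)$ is therefore bounded,
element by element, by its previous value multiplied by
$\bs M_0+C\delta\bs1\bs1^{\mathrm T}$. Here $\bs M_0$ is a fixed nonnegative
lower triangular matrix with diagonal
$(\sqrt\kappa,\kappa,\kappa,\theta|\kappa_\perp|,\sqrt\kappa)$.
By~\eqref{stable}, we can fix $\delta$ so that the perturbed matrix has
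spectral radius less than one. Its powers give~\eqref{one}.
\end{IEEEproof}

\subsection{Contraction for All Perturbations}
Split the $\beta N+1$ real coordinates into $m$ groups of nearly equal size,
and take a $1/2$-net of the unit sphere in each group. The union $\mathcal U$ of
these nets has at most $m5^{\lceil(\beta N+1)/m\rceil}$ points. Every
real-linear map $\bJ$ satisfies
\begin{equation}\label{coarse}
\|\bJ\|_\op\le2\sqrt m\max_{\bu\in\mathcal U}\|\bJ\bu\| .
\end{equation}
We now choose the constants in the following order, all independently of $T$.
\begin{enumerate}
\item Choose $m$ so that $|\mathcal U|\le e^{c_0N/4}$ for large $N$.
\item Choose $k$ so that $2\sqrt m\,C_1\varrho_1^k\le1/4$.
\item Choose $\omega$ so that a product of $k$ factors $\bJ(\bD_j)$ changes by
at most $1/4$ when each factor changes by at most $C\omega$ in operator norm.
\item Choose $\epsilon\le\epsilon_1$ so that $\mathfrak D(\epsilon)$ contains a
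$2\omega$-net in operator norm with at most $e^{c_0N/(4k)}$ points.
\end{enumerate}
The last choice is possible for the following reason. An element of
$\mathfrak D(\epsilon)$ differs from $\bD$ by more than $\omega$ in at most
$\beta\epsilon^2N/\omega^2$ blocks. It suffices to specify the positions of
these blocks and their values to accuracy $\omega$. The logarithm of the number
of choices, divided by $N$, tends to zero with $\epsilon$.

Apply Lemma~\ref{lem_one} to every $\bu\in\mathcal U$ and every $k$-tuple from
the net. The total conditional failure probability is at most
$C(k,T)e^{-c_0N/2}$, which is summable in $N$. Take $\epsilon_0$ from
Lemma~\ref{lem_lin}. By~\eqref{coarse}, eventually \emph{every} product of $k$
matrices $\bJ$ arising in Lemma~\ref{lem_lin}(a) has norm at most $1/2$.

Let $C_2\ge2$ be a Lipschitz constant of $F$ on $\mathcal B$. Let
$\mathcal B'$ be the concentric ball of radius $\epsilon_0/(2C_2^k)$. For large
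$T$, any $k$ steps of $F$, or of the maps $F_t$ with $t\ge T$, that start in
$\mathcal B'$ remain in $\mathcal B$. Hence $F^k$ is $1/2$-Lipschitz on
$\mathcal B'$. With $C_3=kC_2^k$, Lemma~\ref{lem_lin}(b) gives
\[
\|\bst_{t+k}-\bst_\circ\|\le\tfrac12\|\bst_t-\bst_\circ\|+2C_3\zeta_T
\qquad(t\ge T,\ \bst_t\in\mathcal B').
\]
By induction, $\sup_{t\ge T}\|\bst_t-\bst_\circ\|\le C_4\zeta_T$ eventually,
with $C_4$ independent of $T$. The quantities $\hat\bx_t$, $\bq_{t+1}$, and
$v_{t+1}$ are Lipschitz functions of $(\bst_t,\bar v_{t+1})$ near
$(\bst_\circ,v)$. So $\limsup_N\sup_{t>T}\Delta_t$ tends to zero as
$T\to\infty$. Theorem~\ref{thm_fixed} handles $t\le T$, and~\eqref{uniform}
follows.

Now fix one large $T$. The contraction $F^k$ maps $\mathcal B'$ into itself, so
it has a unique fixed point $\bst_\infty$ there, and
$\|\bst_\infty-\bst_\circ\|\le2C_3\zeta_T$. The point $F(\bst_\infty)$ is also
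a fixed point of $F^k$ in $\mathcal B'$, and hence equals $\bst_\infty$. For
$t\ge T$,
\[
\|\bst_{t+k}-\bst_\infty\|\le\tfrac12\|\bst_t-\bst_\infty\|+CC_3|\bar v_t-v| .
\]
Since $\kappa<1$, the last term decays geometrically. This proves the geometric
convergence of $\bst_t$, and hence of $\hat\bx_t$.

It remains to show that $\kappa<1$ for almost every $\sigma^2$. We always have
$\kappa\le1$, because $\SB(\SA(v'))<v'$ for $v'>v_\infty$. The function $\SA$
increases with $\sigma^2$, so $v_\infty$ is nondecreasing in $\sigma^2$ and is
differentiable almost everywhere. At a point of differentiability,
\[
(1-\kappa)\frac{dv_\infty}{d\sigma^2}
=\SB'(\tau_\infty)\frac{\partial\SA}{\partial\sigma^2}(v_\infty).
\]
If $\SB'(\tau_\infty)=0$, then $\kappa=0$. Otherwise the right-hand side is
positive, so $\kappa\ne1$. This completes the proof of
Theorem~\ref{thm_uniform}.

\section{Proof of Theorem~\ref{thm_replica}}\label{sec_replica}
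The algorithm plays no role in this section, and $t,h\ge0$ now denote SNR
parameters. We use the Poincar\'e inequality on $SO(N)$ and
$U(N)$~\cite[Theorem~5.16]{Mec}: a function that is $L$-Lipschitz in the
Frobenius norm has variance at most $CL^2/N$. In the real case we may take
$\bV\in SO(N)$ when applying it, since changing the sign of a column does not
change $\bK$.

\subsection{Reduction}
The hypotheses imply that the eigenvalue distribution converges to $\mu$ in
$W_1$. Since $\bs0\preceq\bs M\preceq\bI$,
\begin{equation}\label{W1}
|\cI_N(\bV\bG\bV^\Hm)-\cI_N(\bV\bG'\bV^\Hm)|
\le\frac1N\sum_n|\lambda_n-\lambda_n'| .
\end{equation}
For $v\in[0,1]$, the integrands in~\eqref{gamma} and~\eqref{potential} are
$1$-Lipschitz in $\lambda$. The denominator in~\eqref{gamma} is at least
$1/(1+\bar\lambda)$. Hence $\gamma(v)$ and $\Psi_\mu(v)$ are locally Lipschitz
in $\mu$ for $W_1$, uniformly in $v\in[0,1]$. By Lemma~\ref{lem_info}(b), both
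sides of~\eqref{replica} are also continuous in $X\in L^2$, uniformly in $N$.

We may therefore truncate and renormalize $X$, cap the eigenvalues, and set a
small fraction of them to zero. In proving part (a), we thus assume that $X$ is
bounded, that $\lambda_n\le\lambda_{\max}$, and that $0<\mu(\{0\})<1$. Then
$\cI_N(\bK)$ is $O(N^{-1/2})$-Lipschitz in $\bV$, so its variance is
$O(N^{-2})$. It is enough to prove convergence of its expectation.

The functions
\[
f_N(t,h)=\E\,\cI_N(\bV(t\bG+h\bI)\bV^\Hm)
\]
are concave and uniformly Lipschitz on $[0,\infty)^2$, with $f_N(0,h)=i(h)$.
Let $f$ be their limit along any subsequence on which they converge locally
uniformly. We must show that $f(1,0)=\cJ(\mu)$.

\subsection{Rotation Identity}
Fix $t,h>0$ and put $d_n=t\lambda_n+h$. Let $\bx^{(1)},\bx^{(2)},\dots$ be
conditionally independent samples from the posterior distribution, given $\bV$
and the observation. Let $\bu$ and $\bu'$ be the first two samples, centered
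and multiplied by $\bV^\Hm$. Define $c_n$ and $k_{nm}$ as the posterior
expectations of $|u_n|^2$ and $u_nu_m$.

\begin{lemma}\label{lem_ward}
For all $n$ and $m$,
\begin{equation}\label{ward}
\E[c_n-c_m]=(d_m-d_n)\,\E[c_nc_m+|k_{nm}|^2].
\end{equation}
\end{lemma}
\begin{IEEEproof}
If $d_n=d_m$, both sides vanish by symmetry. Otherwise, let $\bs e_n$ be the
coordinate vectors, take $\omega\in\F$ with $|\omega|=1$, and put
\[
\bs\Omega=\omega\bs e_n\bs e_m^\Hm-\omega^*\bs e_m\bs e_n^\Hm,\qquad
\bs S=\omega\bs e_n\bs e_m^\Hm+\omega^*\bs e_m\bs e_n^\Hm .
\]
With $\bG_1=t\bG+h\bI$, we have $[\bs\Omega,\bG_1]=(d_m-d_n)\bs S$ and
$[\bs\Omega,\bs S]=2(\bs e_n\bs e_n^\Hm-\bs e_m\bs e_m^\Hm)$. By Haar
invariance, $\E\,\cI_N(\bV e^{s\bs\Omega}\bG_1e^{-s\bs\Omega}\bV^\Hm)$ does not
depend on $s$. Its second derivative at $s=0$, computed by
Lemma~\ref{lem_info}(a), gives
\[
2\,\E[c_n-c_m]=\beta(d_m-d_n)\,\E\big[(\re\bu^\Hm\bs S\bu')^2\big].
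\]
Here $\re\bu^\Hm\bs S\bu'=\re(\omega W)$, with $W=u_n^*u_m'+u_mu_n'^*$. Take
$\omega=1$ in the real case, and average over $\omega\in\{1,\mathrm i\}$ in the
complex case. The right-hand side becomes $(d_m-d_n)\E|W|^2$. The posterior
expectation of $|W|^2$ is $2c_nc_m+2|k_{nm}|^2$.
\end{IEEEproof}

\subsection{Concentration}
The next lemma follows the familiar principle that differentiability of a free
energy forces concentration; see, for example, \cite{Pan}.

\begin{lemma}\label{lem_conc}
Suppose that $f$ is differentiable at $(t,h)\in(0,\infty)^2$, with gradient
$(a,b)$. Along the subsequence,
\[
\hat a:=\frac1N\sum_n\lambda_nc_n\to a,\qquad
\hat b:=\frac1N\sum_nc_n\to b\quad\text{in }L^2,\qquad
\frac1{N^2}\sum_{n,m}\E|k_{nm}|^2\to0 .
\]
\end{lemma}
\begin{IEEEproof}
Represent the observation by two independent channels
$\rho\bB^{1/2}\bV^\Hm\bx+\bz$, with $(\rho,\bB)=(\sqrt t,\bG)$ and
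$(\sqrt h,\bI)$. For a candidate signal $\bx'$, put
$\bs\Delta=\bB^{1/2}\bV^\Hm(\bx-\bx')$ in each channel, and define
\[
\ell(\bx')=-\frac\beta2\sum_{\text{channels}}
\big(\rho^2|\bs\Delta|^2+2\rho\re\bz^\Hm\bs\Delta\big),\qquad
Y=\frac1N\log\int e^{\ell(\bx')}\,dP(\bx'),
\]
where $P$ is the prior. The posterior is proportional to $e^\ell dP$, and
$\E Y=-\beta f_N/2$. Note that $|\bs\Delta|^2\le CN$.

We first show that $Y$ has variance $O(1/N)$. It is $O(N^{-1/2})$-Lipschitz in
the Gaussian noise. Its average over the noise is $O(1)$-Lipschitz in $\bV$.
These two sources are handled by the respective Poincar\'e inequalities. After
a further average over $\bV$, it is $O(N^{-1/2})$-Lipschitz in $\bx$ on a
bounded convex set. Adding $(\beta/2)(t\tr\bG/N+h)\|\bx\|^2$ makes it convex,
because the remaining exponent is affine in $\bx$. The added term has variance
$O(1/N)$. So does a convex $O(N^{-1/2})$-Lipschitz function of independent
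bounded variables, by the Efron--Stein inequality~\cite[Ch.~3]{BLM}.

Now select one channel, and let $\ell'$ be the derivative of $\ell$ in its
amplitude $\rho$. For small real $s$, the posterior expectation of $e^{s\ell'}$
is at most
\[
\exp\{N(Y(\rho+s)-Y(\rho)+Cs^2)\}.
\]
The values $Y(\rho)$ and $Y(\rho+s)$ converge in probability, and their limit
is differentiable at $\rho$. Markov's inequality, with small $s$ of both signs,
shows that $\ell'(\bx^{(1)})/N$ converges in probability to a constant.

At $\bx'=\bx^{(1)}$, the vector $\bz+\rho\bs\Delta$ has the same distribution
as $\bz$, because $\bx$ and $\bx^{(1)}$ are exchangeable given the observation.
Thus $\|\bz+\rho\bs\Delta\|^2-\|\bz\|^2\to0$ in probability. Since
\[
\frac{\ell'}N=-\frac{\beta\rho}2\|\bs\Delta\|^2
-\frac\beta{2\rho}\big(\|\bz+\rho\bs\Delta\|^2-\|\bz\|^2\big),
\]
the bounded variable $\|\bs\Delta\|^2$ converges to a constant in $L^2$. Its
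conditional expectation given $\bV$ and the observation is $2\hat a$ or
$2\hat b$, according to the channel. The limits are $a$ and $b$, because
$(\E\hat a,\E\hat b)=\nabla f_N$, and gradients of concave functions converge
at points where the limit is differentiable.

Finally, the squared distances $\|\bx^{(i)}-\bx^{(j)}\|^2$ with $i\ne j$ all
converge to $2b$ in $L^2$. By polarization,
$\re\ip{\bx^{(1)}-\bx^{(3)}}{\bx^{(2)}-\bx^{(4)}}\to0$ in $L^2$. Averaging over
$\bx^{(3)}$ and $\bx^{(4)}$ gives $\re\ip{\bu}{\bu'}\to0$ in $L^2$. Therefore
\[
N^{-2}\sum_{n,m}\E|k_{nm}|^2=\E\re\big(\ip{\bu}{\bu'}^2\big)
\le\E(\re\ip{\bu}{\bu'})^2\to0,
\]
which is the last claim.
\end{IEEEproof}

\subsection{Hamilton--Jacobi Equation}
Since $\mu$ has an atom at zero, $e(v)$ increases from $0$ to $\infty$, and
$\gamma(v)$ decreases from $\bar\lambda$ to $0$. Define functions $\mathsf H$
and $\Phi$ on $[0,\infty)$ by
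\[
\mathsf H(e(v))=\int\frac{v\lambda\,d\mu}{1+v\lambda}=e(v)\gamma(v),\qquad
\Phi(e)=\int_0^e\frac{\mathsf H(s)}s\,ds .
\]
Thus $\mathsf H(s)/s$ is the R-transform of $\mu$ at $-s$. Differentiation in
$v$ verifies that
\begin{equation}\label{PsiPhi}
\Psi_\mu(v)=i(\gamma(v))+\Phi(e(v))-\gamma(v)e(v).
\end{equation}
Also,
\[
\mathsf H'(e(v))=\frac{\int\lambda(1+v\lambda)^{-2}d\mu}
{\int(1+v\lambda)^{-2}d\mu}\in[0,\bar\lambda].
\]
For $v'>v$, the ratio $(1+v\lambda)^2/(1+v'\lambda)^2$ decreases in $\lambda$.
So this weighted mean decreases in $v$, and \emph{$\mathsf H$ is concave}. We
interpret $\mathsf H(tb)/t$ as $b\mathsf H'(0)$ when $t=0$.

\begin{lemma}\label{lem_HJ}
At every $(t,h)\in[0,\infty)^2$, the function $f$ has a supergradient of the
form $(\mathsf H(tb)/t,\,b)$, with $b\in[0,1]$.
\end{lemma}
\begin{IEEEproof}
Points of differentiability are dense, and limits of supergradients are
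supergradients. It therefore suffices to treat the points in
Lemma~\ref{lem_conc}. Averaging~\eqref{ward} over $m$ gives
\[
\E c_n-\E\hat b=t\,\E[c_n(\hat a-\lambda_n\hat b)]
+\frac tN\sum_m(\lambda_m-\lambda_n)\E|k_{nm}|^2 .
\]
Since $\hat b$ is bounded, Lemma~\ref{lem_conc} implies
\[
\frac1N\sum_n\big|(1-ta+t\lambda_nb)\,\E c_n-b\big|\to0 .
\]
Lemma~\ref{lem_info}(a) gives $\E c_n\le1/(1+t\lambda_n)$, so $ta<1$. Put
$v=tb/(1-ta)$. Then $N^{-1}\sum_n|t\,\E c_n-v/(1+v\lambda_n)|\to0$. Averaging
with the weights $1$ and $\lambda_n$ yields $tb=e(v)$ and
$ta=\mathsf H(e(v))$.
\end{IEEEproof}

We solve the equation with a time step $\epsilon=1/n$ and the grid $t_j=j/n$.

\emph{Upper bound.}
Fix $v\in(0,1]$, and put $e=e(v)$ and $s_j=\mathsf H'(t_je)$. Let $h_n=0$ and
$h_j=h_{j+1}+\epsilon s_j$. Apply Lemma~\ref{lem_HJ} at $(t_j,h_j)$. The
concave function $b\mapsto\mathsf H(t_jb)/t_j-s_jb$ is maximal at $b=e$, so
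\[
f(t_{j+1},h_{j+1})-f(t_j,h_j)\le\epsilon\{\mathsf H(t_je)/t_j-s_je\}.
\]
Sum over $j$ and let $n\to\infty$. We have
$h_0\to\int_0^1\mathsf H'(te)\,dt=\gamma(v)$ and
$\int_0^1\mathsf H(te)\,dt/t=\Phi(e)$. By~\eqref{PsiPhi},
$f(1,0)\le\Psi_\mu(v)$.

\emph{Lower bound.}
Start from $h_n=0$ and go backward. Given $h_j$, let $b_j$ be provided by
Lemma~\ref{lem_HJ} at $(t_j,h_j)$. Put $s_j=\mathsf H'(t_jb_j)$ and
$h_{j-1}=h_j+\epsilon s_j$. This time the maximum is attained at $b_j$. Hence,
for \emph{every} $e\ge0$,
\[
f(t_j,h_j)-f(t_{j-1},h_{j-1})
\ge\epsilon\{\mathsf H(t_jb_j)/t_j-s_jb_j\}
\ge\epsilon\{\mathsf H(t_je)/t_j-s_je\}.
\]
Sum over $j$, and let $n\to\infty$ along a sequence on which $h_0$ converges to
some $\gamma_0\in[0,\bar\lambda]$. We obtain
\[
f(1,0)\ge i(\gamma_0)+\Phi(e)-\gamma_0e\qquad\text{for all }e\ge0 .
\]
Since $\Phi(e)\to\infty$, we must have $\gamma_0>0$. Thus $\gamma_0=\gamma(v)$
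for some $v\ge0$. Taking $e=e(v)$ gives $f(1,0)\ge\Psi_\mu(v)\ge\cJ(\mu)$. This
proves part (a).

\subsection{Minimum Mean-Square Error}
We return to general $X$ and $\mu$, and suppose that $v_*$ is unique. We first
show that, as $\mu'\to\mu$ in $W_1$,
\begin{equation}\label{envelope}
\cJ(\mu')-\cJ(\mu)=\int\log(1+v_*\lambda)\,d(\mu'-\mu)+o(W_1(\mu',\mu)).
\end{equation}
The left-hand side lies between the values of $\Psi_{\mu'}-\Psi_\mu$ at $v_*$
and at a minimizer $v'$ of $\Psi_{\mu'}$. By uniform convergence, $v'\to v_*$.
The change in $\gamma$ is $O(W_1)$, and it enters~\eqref{potential} with the
coefficient $\mmse(\SA(v))-e(v)$, which vanishes at $v_*$. Also,
$\log(1+v'\lambda)-\log(1+v_*\lambda)$ is $|v'-v_*|$-Lipschitz in $\lambda$.
These observations prove~\eqref{envelope}.

The conditional MMSE is $N^{-1}\tr\bs M(\bK)$. By concavity it is at least
$\{\cI_N(\bK+\epsilon\bI)-\cI_N(\bK)\}/\epsilon$. Apply part (a) to both terms,
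let $\epsilon\to0$, and use~\eqref{envelope}. This gives
\begin{equation}\label{lowerMMSE}
\liminf_{N\to\infty}N^{-1}\tr\bs M(\bK)\ge e(v_*)\quad\text{a.s.}
\end{equation}
The MMSE lies in $[0,1]$, so it remains to bound its expectation from above. We
cannot subtract $\epsilon\bI$ from a singular matrix, so small eigenvalues need
a separate argument.

Put $b_n(\bG)=\E[\bV^\Hm\bs M(\bV\bG\bV^\Hm)\bV]_{nn}$. Take a small $s>0$ that
is not an atom of $\mu$, and let $\mathcal A=\{n:\lambda_n>s\}$. Lower the
eigenvalues in $\mathcal A$ by $\epsilon<s$. Concavity, part (a),
and~\eqref{envelope} give, after $\epsilon\to0$,
\begin{equation}\label{large}
\limsup_{N\to\infty}\frac1N\sum_{n\in\mathcal A}b_n(\bG)
\le\int_{\lambda>s}\frac{v_*\,d\mu}{1+v_*\lambda}.
\end{equation}

Next we claim that raising one eigenvalue $\lambda_n$ by at most $s$ decreases
$b_n$ by at most $\omega(s)$, where $\omega(s)\to0$ as $s\to0$, uniformly in $N$
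and $\bG$. The increase adds one Gaussian observation, of SNR at most $s$, of
the scalar $\xi=[\bV^\Hm\bx]_n$. This observation carries at most $s$ nats. The
decrease of $b_n$ is the mean-square change in the posterior mean of $\xi$. Split
$\xi$ according to whether $|\xi|\le K$. Pinsker's inequality bounds the square
root of the decrease by
\[
(2K^2s)^{1/2}+\big(\E[|\xi|^21_{\{|\xi|>K\}}]\big)^{1/2}.
\]
The variable $|\xi|^2$ is distributed as the product of the independent
variables $\|\bx\|^2$ and $N|V_{11}|^2$. Both are uniformly integrable in $N$,
and the claim follows.

For small $p>0$, let $\mathcal T$ consist of the $\lfloor pN\rfloor$ indices in
$\mathcal A$ with the smallest eigenvalues. Let $\bG^s$ and $\bG^0$ be obtained
from $\bG$ by replacing these eigenvalues by $s$ and by $0$. Take
$n\notin\mathcal A$ and $j\in\mathcal T$, and let $\tilde\bG$ be $\bG^s$ with
its $n$th eigenvalue raised to $s$. Monotonicity, the claim, and the symmetry
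between equal eigenvalues give
\[
b_n(\bG)\le b_n(\bG^s)\le b_n(\tilde\bG)+\omega(s)
=b_j(\tilde\bG)+\omega(s)\le b_j(\bG^s)+\omega(s).
\]
By concavity,
\[
b_j(\bG^s)\le\frac{N}{s|\mathcal T|}\,
\E\{\cI_N(\bV\bG^s\bV^\Hm)-\cI_N(\bV\bG^0\bV^\Hm)\}.
\]
Let $N\to\infty$ and then $p\to0$. By part (a) and~\eqref{envelope}, the
right-hand side tends to $s^{-1}\log(1+v_*s)\le v_*$. Combining this
with~\eqref{large}, we obtain
\[
\limsup_{N\to\infty}\frac1N\sum_nb_n(\bG)
\le\int_{\lambda>s}\frac{v_*\,d\mu}{1+v_*\lambda}+(v_*+\omega(s))\,\mu([0,s]).
\]
The right-hand side tends to $e(v_*)$ as $s\to0$. Together
with~\eqref{lowerMMSE}, this proves~\eqref{MMSE}.

Finally, let $\mu_t$ be the image of $\mu$ under $\lambda\mapsto t\lambda$. By
part (a), $\cJ(\mu_t)$ is concave in $t>0$, so it is differentiable outside a
countable set. If $v$ minimizes $\Psi_{\mu_t}$, then the smooth function
$t'\mapsto\Psi_{\mu_{t'}}(v)$ touches $\cJ(\mu_{t'})$ from above at $t$. Its
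slope there is $\int v\lambda(1+vt\lambda)^{-1}d\mu$, which is strictly
increasing in $v$. So the minimizer is unique wherever $\cJ(\mu_t)$ is
differentiable. This completes the proof of Theorem~\ref{thm_replica}.

\appendices
\section{Proof of Lemma~\ref{lem_explore}}\label{app_explore}
Given the earlier answers, $\bV$ restricts to a Haar-distributed isometry from
$(\bV^\Hm\cS)^\perp$ onto $\cS^\perp$; see \cite[Lemma~3]{Tak} and~\cite{RSF}.
The next answer is therefore uniform on the unit sphere of the relevant
orthogonal complement. On an enlarged probability space, it equals
$(\bs\xi_j-\bs\pi_j)/\|\bs\xi_j-\bs\pi_j\|$. Here $\bs\xi_j$ is a standard
Gaussian vector independent of the past, and $\bs\pi_j$ is its projection onto
the subspace already explored on that side.

The variable $\beta\sum_j|\bs\pi_j|^2$ is chi-square with a number of degrees
of freedom that does not depend on $N$. Hence, for $\delta'>0$,
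\[
\sum_j\|\bs\pi_j\|^2\le\delta'^2,\qquad
\max_j\big|\|\bs\xi_j\|-1\big|\le\delta'
\]
hold outside an event of probability $Ce^{-cN}$. The exponent $c$ depends only
on $\delta'$; the number of queries affects only $C$. Let $\bs G$ be the matrix
of the answers of one type, and let $\bs\Xi$ be the matrix of the corresponding
$\bs\xi_j$. The columns of $\bs G$ are orthonormal, so outside this event
\begin{equation}\label{couple}
\|(\bs G-\bs\Xi)\bs c\|\le3\delta'|\bs c|
\quad\text{for all coefficient vectors }\bs c .
\end{equation}

For (b), fix $\bs c,\bs c'$ of Euclidean norm one. The variable
$\re\ip{\bs\Xi\bs c}{\bs E_i\bs\Xi\bs c'}$ is an average of $N$ independent
variables with sub-exponential norm $O(L)$. Its mean is
$\operatorname{tr}(\bs E_i)\re\bs c^\Hm\bs c'$. Bernstein's inequality bounds
the probability of a deviation $\delta'$ by $2e^{-c(\delta',L)N}$. A union
bound over $i$ and over a $1/4$-net of the coefficient sphere changes only the
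prefactor. Also, $\beta|P_{\mathcal W}\bs\Xi|^2$ is chi-square with boundedly
many degrees of freedom. Choose $\delta'$ small in terms of $(\delta,L)$ and
use~\eqref{couple}.

For (a), the tuple $(\bx,\bs\Xi)$ converges empirically a.s.\ to the product of
the distribution of $X$ and a standard Gaussian distribution. To see this,
condition on the signal sequence and apply Hoeffding's inequality and the
Borel--Cantelli lemma to a countable convergence-determining family of bounded
functions. Then use the strong law of large numbers for $\bx$, and chi-square
tail bounds for the second moments of $\bs\Xi$. By~\eqref{couple} and the
Borel--Cantelli lemma, $\bu_j=\bs\Xi\bs c_j+o(1)$ with bounded $\bs c_j$. Along
any subsequence on which the $\bs c_j$ converge, the limit is as stated, and it
is determined by the limiting Gram matrix.

\section{Proofs of Lemmas~\ref{lem_scalar} and~\ref{lem_info}(b)}
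\label{app_scalar}
We have $\Pr(|X|\le2)\ge1/2$, so the normalizing constant
$\E\exp(-\beta|r-X|^2/2\tau)$ of the posterior is at least
$\frac12\exp(-\beta(|r|+2)^2/2\tau)$. Its reciprocal is the posterior
expectation of $\exp(\beta|r-X|^2/2\tau)$. Jensen's inequality gives
\[
\E[|X-r|^2\mid r]\le(|r|+2)^2+(2\tau/\beta)\log2,
\]
which is the growth bound in Lemma~\ref{lem_scalar}.

For fixed $\tau$, the posteriors form an exponential family in $r$. If $\chi$
is bounded, its log-Laplace transform has a bounded Hessian. All posteriors are
then uniformly sub-Gaussian around their means, and their central moments are
bounded. The $r$-derivatives of $\eta$ and $\chi$ are multiples of posterior
cumulants of order at least two, so they are bounded. Their $\tau$-derivatives
are $\beta/(2\tau^2)$ times the posterior covariances of $X$ and $|X-\eta|^2$
with
\[
|r-X|^2=|r-\eta|^2-2\re\{(r-\eta)^*(X-\eta)\}+|X-\eta|^2 .
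\]
These covariances are $O(1+|r|)$. This proves Lemma~\ref{lem_scalar}.

For Lemma~\ref{lem_info}(b) we follow the idea of~\cite{PW}. Let
$\by=\bK^{1/2}\bx+\bz$ and $\by'=\bK^{1/2}\bx'+\bz$, and let $p'$ be the
density of $\by'$. The function $-\log p'$ has gradient $\beta\E[\bz|\by']$ and
real Hessian at most $\beta\bI$. The differential entropies therefore satisfy
\[
h(\by)\le-\E\log p'(\by)
\le h(\by')+\beta\,\E\re\{\E[\bz|\by']^\Hm(\by-\by')\}
+\frac\beta2\E|\by-\by'|^2
\le h(\by')+\frac{\beta N}2(2\epsilon+\epsilon^2).
\]
Exchanging $X$ and $X'$ completes the proof.

\begin{thebibliography}{99}
\bibitem{Minka} T.~P. Minka, ``Expectation propagation for approximate Bayesian
inference,'' in \emph{Proc. UAI}, 2001.
\bibitem{OW} M.~Opper and O.~Winther, ``Expectation consistent approximate
inference,'' \emph{J. Mach. Learn. Res.}, vol.~6, 2005.
\bibitem{MP} J.~Ma and L.~Ping, ``Orthogonal AMP,'' \emph{IEEE Access}, vol.~5,
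2017.
\bibitem{Tak} K.~Takeuchi, ``Rigorous dynamics of expectation-propagation-based
signal recovery from unitarily invariant measurements,'' \emph{IEEE Trans. Inf.
Theory}, vol.~66, 2020.
\bibitem{RSF} S.~Rangan, P.~Schniter, and A.~K. Fletcher, ``Vector approximate
message passing,'' \emph{IEEE Trans. Inf. Theory}, vol.~65, 2019.
\bibitem{TUK} K.~Takeda, S.~Uda, and Y.~Kabashima, ``Analysis of CDMA systems
that are characterized by eigenvalue spectrum,'' \emph{Europhys. Lett.},
vol.~76, 2006.
\bibitem{TCVS} A.~M. Tulino, G.~Caire, S.~Verd\'u, and S.~Shamai, ``Support
recovery with sparsely sampled free random matrices,'' \emph{IEEE Trans. Inf.
Theory}, vol.~59, 2013.
\bibitem{Bol} E.~Bolthausen, ``An iterative construction of solutions of the
TAP equations for the Sherrington--Kirkpatrick model,'' \emph{Commun. Math.
Phys.}, vol.~325, 2014.
\bibitem{BM} M.~Bayati and A.~Montanari, ``The dynamics of message passing on
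dense graphs, with applications to compressed sensing,'' \emph{IEEE Trans. Inf.
Theory}, vol.~57, 2011.
\bibitem{Haa} U.~Haagerup, ``An example of a non nuclear $C^*$-algebra, which
has the metric approximation property,'' \emph{Invent. Math.}, vol.~50, 1979.
\bibitem{Mou} J.-C. Mourrat, ``Hamilton--Jacobi equations for mean-field
disordered systems,'' \emph{Ann. H. Lebesgue}, vol.~4, 2021.
\bibitem{CMX} H.-B. Chen, J.-C. Mourrat, and J.~Xia, ``Statistical inference of
finite-rank tensors,'' \emph{Ann. H. Lebesgue}, vol.~5, 2022.
\bibitem{Fan} Z.~Fan, ``Approximate message passing algorithms for rotationally
invariant matrices,'' \emph{Ann. Statist.}, vol.~50, 2022.
\bibitem{CR} C.~Cademartori and C.~Rush, ``A non-asymptotic analysis of
generalized approximate message passing algorithms with right rotationally
invariant designs,'' arXiv:2302.00088.
\bibitem{LW} G.~Li and Y.~Wei, ``A non-asymptotic framework for approximate
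message passing in spiked models,'' arXiv:2208.03313.
\bibitem{CSX} Y.~Chen, Y.~Shen, and X.~Xu, ``Approximate message passing with
random initialization for phase retrieval,'' arXiv:2608.01654.
\bibitem{CFM} M.~Celentano, Z.~Fan, and S.~Mei, ``Local convexity of the TAP
free energy and AMP convergence for $\mathbb Z_2$-synchronization,''
\emph{Ann. Statist.}, vol.~51, 2023.
\bibitem{Tak22} K.~Takeuchi, ``On the convergence of orthogonal/vector AMP:
Long-memory message-passing strategy,'' \emph{IEEE Trans. Inf. Theory},
vol.~68, 2022.
\bibitem{CZK} F.~Caltagirone, L.~Zdeborov\'a, and F.~Krzakala, ``On convergence
of approximate message passing,'' in \emph{Proc. IEEE ISIT}, 2014.
\bibitem{TK} T.~Takahashi and Y.~Kabashima, ``Macroscopic analysis of vector
approximate message passing in a model mismatch setting,'' arXiv:2001.02824.
\bibitem{RP} G.~Reeves and H.~D. Pfister, ``The replica-symmetric prediction
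for compressed sensing with Gaussian matrices is exact,'' arXiv:1607.02524.
\bibitem{BMDK} J.~Barbier, N.~Macris, M.~Dia, and F.~Krzakala, ``Mutual
information and optimality of approximate message-passing in random linear
estimation,'' \emph{IEEE Trans. Inf. Theory}, vol.~66, 2020.
\bibitem{BMMK} J.~Barbier, N.~Macris, A.~Maillard, and F.~Krzakala, ``The
mutual information in random linear estimation beyond i.i.d.\ matrices,'' in
\emph{Proc. IEEE ISIT}, 2018.
\bibitem{LFSW} Y.~Li, Z.~Fan, S.~Sen, and Y.~Wu, ``Random linear estimation
with rotationally-invariant designs: Asymptotics at high temperature,''
arXiv:2212.10624.
\bibitem{LCHZ} L.~Liu, Y.~Chi, S.~Huang, and Z.~Zhang, ``Random multiplexing,''
arXiv:2512.24087.
\bibitem{FMWW} Z.~Fan, T.~Misiakiewicz, L.~Wang, and G.~G. Wen, ``Dynamical
mean-field limit and replica-symmetric free energy for the
orthogonally-invariant SK model,'' arXiv:2607.10102.
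\bibitem{OAI} OpenAI, ``All-temperature pressure for orthogonally invariant
Ising spin glasses,'' preprint, github.com/openai/math, 2026.
\bibitem{PV} D.~P. Palomar and S.~Verd\'u, ``Gradient of mutual information in
linear vector Gaussian channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~52,
2006.
\bibitem{PP} M.~Payar\'o and D.~P. Palomar, ``Hessian and concavity of mutual
information, differential entropy, and entropy power in linear vector Gaussian
channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~55, 2009.
\bibitem{RPD} G.~Reeves, H.~D. Pfister, and A.~Dytso, ``Mutual information as a
function of matrix SNR for linear Gaussian channels,'' in \emph{Proc. IEEE
ISIT}, 2018.
\bibitem{Mec} E.~S. Meckes, \emph{The Random Matrix Theory of the Classical
Compact Groups}. Cambridge Univ. Press, 2019.
\bibitem{Pan} D.~Panchenko, ``The Ghirlanda--Guerra identities for mixed
$p$-spin model,'' \emph{C. R. Math. Acad. Sci. Paris}, vol.~348, 2010.
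\bibitem{BLM} S.~Boucheron, G.~Lugosi, and P.~Massart, \emph{Concentration
Inequalities}. Oxford Univ. Press, 2013.
\bibitem{PW} Y.~Polyanskiy and Y.~Wu, ``Wasserstein continuity of entropy and
outer bounds for interference channels,'' \emph{IEEE Trans. Inf. Theory},
vol.~62, 2016.
\end{thebibliography}
\end{document}
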